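\documentclass[reqno]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title[BPRE with arbitrary types and random Cantor sets]{Subcritical branching processes in random environment with arbitrary types, and Cantor sets with overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exponential rate of decay of the survival probability for a branching process in an i.i.d.\ random environment with an arbitrary set of types, without positivity or second moment assumptions. From this we obtain the dimension of every Galton--Watson subset of a self-similar set, with no separation condition, and the dimensions of all projections of a general fractal percolation. As a further consequence, every self-conformal measure satisfies the multifractal formalism in the range corresponding to moments of order between $0$ and $1$. We show that the formalism can fail for moments of order greater than $1$.
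\end{abstract}
\maketitle

\section{Introduction and statement of results}

The subject of this paper is the survival probability of a branching process in random environment (BPRE) whose particles may have infinitely many types. One may think of a population in which each individual carries a trait, such as its position or its age. The rules of reproduction are drawn anew in every season, and the same draw acts on all individuals.

We first fix the model. Let $\mathbb{X}$ be a standard Borel space of \textit{types}. A population is a finite counting measure $z$ on $\mathbb{X}$, and $|z|$ is its size. The \textit{environment} is a sequence $\xi=(\xi_1,\xi_2,\ldots)$ of i.i.d.\ random elements. Given $\xi$, particles reproduce independently, and the children of a type $x$ particle of generation $n-1$ form a population whose law is a fixed measurable function of $(x,\xi_n)$. We denote the $n$th generation by $Z_n$. The law of the process started from $z$ is $\PP_z$, and we write $\PP_x$ if $z$ consists of one particle of type $x$. The letters $c$ and $C$ stand for positive constants, and $a\asymp b$ means that $ca\le b\le Ca$.

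For finitely many types, subcritical processes have been studied by Vatutin and Wachtel~\cite{VW}, Vatutin and Dyakonova~\cite{VD}, and Peign\'e and Pham~\cite{PP}. These papers rest on an exponential change of measure for products of mean matrices with comparable entries. It is pointed out in \cite{VW} that the classification of multitype processes and the behaviour of their survival probability are not known in general.

Our first aim is to determine the rate of extinction with no structural assumption on the means. Our second aim is to solve, for arbitrary overlaps, the geometric problem for which this rate was computed in the one-type case \cite{De,DG}: to find the dimension of a projected random Cantor set. In general this problem leads to infinitely many types, and the spectral theory used in the papers above is not available for it.

We impose two conditions.

\begin{itemize}
\item \textbf{Condition H0.} $\inf_{x}\E_x|Z_1|>0$.
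\item \textbf{Condition H1.} $\sup_{x}\E_x[|Z_1|;|Z_1|>A]\to0$ as $A\to\infty$.
\end{itemize}

If $\mathbb{X}$ is finite, they say only that the expected numbers of children are positive and finite. Put
\begin{equation*}
M_n(x):=\E_x\big[|Z_n|\,\big|\,\xi\big],\qquad a_n(\theta):=\inf_{x}\E\big[M_n(x)^\theta\big],\qquad 0<\theta\le1.
\end{equation*}
We shall see that $a_n(\theta)$ is supermultiplicative in $n$, so that the limit
\begin{equation*}
\lambda(\theta):=\lim_{n\to\infty}a_n(\theta)^{1/n}
\end{equation*}
exists. Set $\rho:=\inf_{0<\theta\le1}\lambda(\theta)$.

\begin{theorem}\label{T1}
Let Conditions $\mathbf{H0}$ and $\mathbf{H1}$ hold.
\begin{itemize}
\item[(a)] We have
\begin{equation*}
\lim_{n\to\infty}\Big(\inf_x\PP_x(|Z_n|>0)\Big)^{1/n}=\rho .
\end{equation*}
Moreover, $\PP_x(|Z_n|>0)^{1/n}\to\rho$ for every type $x$ such that
\begin{equation}\label{regular}
\big(\E[M_n(x)^\theta]\big)^{1/n}\to\lambda(\theta),\qquad 0<\theta\le1.
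\end{equation}
\item[(b)] For every $\eta\in(0,1]$,
\begin{equation*}
\lim_{n\to\infty}\Big(\inf_x\E_x|Z_n|^\eta\Big)^{1/n}=\inf_{\eta\le\theta\le1}\lambda(\theta).
\end{equation*}
\end{itemize}
\end{theorem}

For one type, part (a) is due to Dekking~\cite{De}, Liu~\cite{Li}, and D'Souza and Hambly~\cite{DH}; see \cite{GL,GKV} for sharper asymptotics. If $\mathbb{X}$ is finite and the expectation of the mean matrix $\mathbf{M}$ is irreducible, then every type satisfies \eqref{regular}, and
\begin{equation}\label{matrix}
\lambda(\theta)=\lim_{n\to\infty}\big(\E\|\mathbf{M}_1\cdots\mathbf{M}_n\|^\theta\big)^{1/n}
\end{equation}
is the function used in \cite{VW,VD,PP}. Condition \eqref{regular} also holds when the law of $M_n(x)$ does not depend on $x$. This covers branching random walks on any countable group in a space-time environment which is i.i.d.\ in time and stationary in space.

Under their stronger assumptions, the papers \cite{VW,VD,PP} also give the order of the factor in front of $\rho^n$, namely $1$, $n^{-1/2}$ and $n^{-3/2}$ respectively. We do not determine this factor, and no such list can exist in our setting. Indeed, let a particle of type $i\in\mathbb{N}$ have one child, of type $i+1$, with probability $c_i$, and no child otherwise. Suitable sequences $c_i\uparrow\rho$ produce every factor $n^{-\gamma}$, $\gamma>0$, and every factor $e^{-n^\gamma}$, $0<\gamma<1$.

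We turn to random Cantor sets. Let $J\subset\mathbb{R}^d$ be a compact set of diameter $1$, and let $f_1,\ldots,f_b$ be injective contractions of $J$ with $J=\bigcup_if_i(J)$. The sets $f_i(J)$ may overlap in any way. For a word $w=i_1\ldots i_n$ put
\begin{equation*}
f_w:=f_{i_1}\circ\cdots\circ f_{i_n},\qquad J_w:=f_w(J),\qquad r_w:=\operatorname{diam}J_w .
\end{equation*}
Let $\nu$ be a probability measure on $\{1,\ldots,b\}^{\mathbb{N}}$, and let $\nu[w]$ be the mass of the set of sequences starting with $w$. Denote by $\mu$ the image of $\nu$ under the map which sends $i_1i_2\ldots$ to the point $\bigcap_nJ_{i_1\ldots i_n}$. We require the following, uniformly in all words $w,v$.

\begin{itemize}
\item \textbf{Condition H2.} $|f_w(x)-f_w(y)|\asymp r_w|x-y|$ for $x,y\in J$.
\item \textbf{Condition H3.} $\nu[wv]\asymp\nu[w]\,\nu[v]>0$.
\end{itemize}

Condition \textbf{H2} holds for similarities and, by bounded distortion, for $C^{1+\varepsilon}$ conformal systems. Condition \textbf{H3} holds for Bernoulli measures and for Gibbs measures of H\"older potentials. Thus $\mu$ may be any self-similar or self-conformal measure other than a point mass.

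Consider a branching process whose particles carry words. It starts with one particle carrying the empty word. Each particle with word $w$ has, independently of the others, random numbers of children with words $w1,\ldots,wb$. The joint law of these numbers depends only on $w$. Let $m_w$ be the expected number of particles with word $w$.

\begin{itemize}
\item \textbf{Condition H4.} The numbers of children are uniformly integrable, and $m_w\asymp\nu[w]\,r_w^{-s}$ for some $s>0$.
\end{itemize}

The \textit{random Cantor set} of this process is
\begin{equation*}
K:=\bigcap_{n\ge1}\bigcup\{J_w:\ w\text{ is carried by a particle of generation }n\}.
\end{equation*}
In the basic example the $f_i$ are similarities and the offspring law is fixed, with positive finite means $m_1,\ldots,m_b$ whose sum exceeds $1$. Then $s$ solves $\sum_im_ir_i^s=1$, and $\mu$ is the self-similar measure with weights $m_ir_i^s$.

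A special case, up to scaling, is \textit{fractal percolation}. Here $[0,1]^d$ is divided into $L^d$ congruent cubes, a random collection of them with an arbitrary law is retained, and this is repeated independently inside each retained cube. In this case $m_i$ is the probability of retaining the $i$th cube, and $\sum_im_i=L^s>1$.

Let $\mathcal{D}_n$ be the partition of $\mathbb{R}^d$ into half-open dyadic cubes of side $2^{-n}$. The $L^\theta$-spectrum of $\mu$ is the concave function
\begin{equation*}
\tau(\theta)=\tau_\mu(\theta):=\liminf_{n\to\infty}\Big(-\frac1n\log_2\sum_{Q\in\mathcal{D}_n}\mu(Q)^\theta\Big),\qquad\theta>0 .
\end{equation*}
Set
\begin{equation*}
D(\mu,s):=\inf_{0<\theta\le1}\big(s\theta-\tau_\mu(\theta)\big).
\end{equation*}
We write $\dim_H$ and $\dim_B$ for the Hausdorff and box dimensions.

\begin{theorem}\label{T2}
The following statements hold almost surely on $\{K\ne\emptyset\}$.
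\begin{itemize}
\item[(a)] Under Conditions $\mathbf{H2}$--$\mathbf{H4}$,
\begin{equation*}
\dim_HK=\dim_BK=D(\mu,s).
\end{equation*}
\item[(b)] If $K$ is a fractal percolation then, simultaneously for all linear maps $\pi:\mathbb{R}^d\to\mathbb{R}^d$,
\begin{equation*}
\dim_H\pi K=\dim_B\pi K=D(\pi\mu,s).
\end{equation*}
\end{itemize}
\end{theorem}

The regimes of BPRE's thus have a geometric meaning. The overlaps cause no loss of dimension, that is, $\dim_HK=s$, if and only if $s\le\tau'(1-)$. This corresponds to strongly and intermediately subcritical processes. The interval $\tau'(1-)<s<\tau'(0+)$ corresponds to weakly subcritical processes. For $s\ge\tau'(0+)$ the dimension no longer depends on $s$.

For constructions without overlaps, the equality $\dim_HK=s$ goes back to Hawkes~\cite{Ha}, Falconer~\cite{Fa86}, and Mauldin and Williams~\cite{MW}. Coordinate projections of fractal percolation were treated by Dekking and Grimmett~\cite{DG} and by Falconer~\cite{Fa89}. There two projected cubes either coincide or have disjoint interiors, and one type suffices. Rams and Simon~\cite{RS} considered all directions for homogeneous percolation, and Falconer and Jin~\cite{FJ} considered systems with dense rotations. In both cases the projections have the largest possible dimension. Orgov\'anyi and Simon~\cite{OS} used multitype BPRE's to study the Lebesgue measure of rational projections, and Lai and Loreti~\cite{LL} studied an overlapping example connected with the golden mean.

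For rational projections the answer is expressed by the function \eqref{matrix}. Take the maps $x\mapsto(x+i)/L$ with integers $0\le i\le p(L-1)$, and set $m_i=0$ for all indices which are not used. Let $\mathbf{M}$ be chosen uniformly from the matrices $(m_{Li+a-j})_{i,j=0}^{p-1}$, $0\le a<L$. The $(i,j)$ entry of the product corresponding to $a_1,\ldots,a_n$ is the expected number of particles of generation $n$ with $L^nf_w(0)=L^ni+\sum_ka_kL^{n-k}-j$. Hence $s\theta-\tau(\theta)=1+\log_L\lambda(\theta)$, with $\lambda$ given by \eqref{matrix}, and
\begin{equation*}
\dim_HK=1+\inf_{0<\theta\le1}\log_L\lambda(\theta).
\end{equation*}

Our last result is deterministic. For $0<\alpha<\infty$ put
\begin{equation*}
E(\alpha):=\Big\{x:\ \lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=\alpha\Big\},\qquad
\tau^*(\alpha):=\inf_{\theta>0}\big(\alpha\theta-\tau(\theta)\big),
\end{equation*}
where $B(x,r)$ is the closed ball. On the increasing part of the spectrum, that is, for $\tau'(\infty)\le\alpha\le\tau'(0+)$, the \textit{multifractal formalism} is the prediction that $\dim_HE(\alpha)=\tau^*(\alpha)$.

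\begin{theorem}\label{T3}\hfill
\begin{itemize}
\item[(a)] Under Conditions $\mathbf{H2}$ and $\mathbf{H3}$,
\begin{equation*}
\dim_HE(\alpha)=\tau^*(\alpha)
\end{equation*}
for all $\alpha\in(0,\infty)$ with $\tau'(1-)\le\alpha\le\tau'(0+)$.
\item[(b)] Let $\mu$ be the law of $\sum_{k\ge1}\omega_k\beta^{k-1}$, where the $\omega_k$ are independent and take the values $0$ and $1$ with probabilities $2/3$ and $1/3$. For Lebesgue almost every $\beta\in(2^{2/3}/3,\,5/9)$ there are $\theta_0\in(1,2)$ and $\alpha_0$ such that $\tau'(\theta_0+)\le\alpha_0<1=\tau'(\theta_0-)$ and
\begin{equation*}
\dim_HE(\alpha)<\tau^*(\alpha)\quad\text{for all }\alpha\in(\alpha_0,1).
\end{equation*}
\end{itemize}
\end{theorem}

Hu and Lau~\cite{HL} showed that overlaps can destroy the formalism on the decreasing part of the spectrum. On the increasing part it was proved under weak separation conditions by Feng and Lau~\cite{FL} and by Feng~\cite{Fe12}. For arbitrary self-conformal measures, Feng~\cite{Fe07} proved it at the points $\alpha=\tau'(\theta)$ where $\theta>1$ is a point of differentiability. Barral and Feng~\cite{BF} obtained part (a) for self-similar systems satisfying a regularity condition, which on the line follows from exponential separation. Level sets of biased Bernoulli convolutions were studied in \cite{JSS}.

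To our knowledge, it was not known whether the formalism holds on the increasing part for every self-similar measure. Theorem~\ref{T3} and \cite{Fe07} give the answer. The formalism holds there except possibly at the endpoint $\tau'(\infty)$ and on the intervals over which $\tau'$ jumps at points $\theta\ge1$, and on such an interval it can fail.

The main step in the proofs is the construction in Section~\ref{S22}. It replaces the change of measure with a fixed parameter $\theta$ by a test function whose exponent varies slowly with the size of the population.

\section{Proof of Theorem~\ref{T1}}

\subsection{Preliminary estimates}

Put $m:=\max(1,\sup_x\E_x|Z_1|)$. Since $|Z_n|$ is an integer, Jensen's inequality gives
\begin{equation}\label{upper}
\PP_x(|Z_n|>0)\le\E_x|Z_n|^\eta\le\E_x|Z_n|^\theta\le\E[M_n(x)^\theta]\le m^n,\qquad0<\eta\le\theta\le1 .
\end{equation}
In particular, $a_1(\theta)\ge\inf_x\PP_x(|Z_1|>0)$, and this number is positive by \textbf{H0} and \textbf{H1}.

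We may write $M_{n+k}(x)=M_n(x)\int M_k'(y)\,\sigma(dy)$. Here $\sigma$ is a probability measure determined by $x$ and $\xi_1,\ldots,\xi_n$, while $M'_k$ is the copy of $M_k$ built from $\xi_{n+1},\ldots,\xi_{n+k}$. By the concavity of $u\mapsto u^\theta$ and by independence,
\begin{equation*}
a_{n+k}(\theta)\ge a_n(\theta)a_k(\theta).
\end{equation*}
Therefore $\lambda(\theta)$ exists and
\begin{equation}\label{sup}
\lambda(\theta)=\sup_na_n(\theta)^{1/n}\ge a_1(\theta).
\end{equation}
Thus $\rho>0$. All upper bounds in Theorem~\ref{T1} follow from \eqref{upper}.

\begin{lemma}\label{L1}
Assume $\mathbf{H1}$, fix $k$, and put $\zeta_k:=|Z_k|/|Z_0|$. The laws of $\zeta_k$ under $\PP_z$, $z\ne0$, are uniformly integrable, and
\begin{equation*}
\lim_{N\to\infty}\sup_{|z|\ge N}\E_z\big|\zeta_k-\E_z[\zeta_k|\xi]\big|=0 .
\end{equation*}
\end{lemma}

\begin{proof}
The variable $\zeta_1$ is an average of variables from the family in \textbf{H1}, which gives uniform integrability for $k=1$. By the Markov property,
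\begin{equation*}
\E_z[\zeta_{k+1};\zeta_{k+1}>A^2]\le m\,\E_z[\zeta_k;\zeta_k>A]+m^k\sup_{z'\neq0}\E_{z'}[\zeta_1;\zeta_1>A],
\end{equation*}
and the first claim follows by induction. Given $\xi$, the variable $\zeta_k$ is an average of $|z|$ independent terms. Truncating each of them at level $A$, we get
\begin{equation*}
\E_z\big|\zeta_k-\E_z[\zeta_k|\xi]\big|\le A|z|^{-1/2}+2\sup_x\E_x(|Z_k|-A)^+ .
\end{equation*}
This proves the second claim.
\end{proof}

\subsection{A power function with slowly varying exponent}\label{S22}

Fix $\eta\in(0,1]$ and $0<\beta<\inf_{[\eta,1]}\lambda$. For each $k$ the variables $M_k(x)$, $x\in\mathbb{X}$, are uniformly integrable by Lemma~\ref{L1}. Hence the functions $\theta\mapsto\E[M_k(x)^\theta]$ are equicontinuous on $[\eta,1]$, and $a_k$ is continuous there. The sets
\begin{equation*}
\{\theta\in[\eta,1]:a_{2^j}(\theta)>\beta^{2^j}\},\qquad j\ge1,
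\end{equation*}
are relatively open, increase with $j$, and cover $[\eta,1]$. By compactness there are $k$ and $\varepsilon>0$ such that
\begin{equation*}
a_k(\theta)\ge\beta^k+3\varepsilon,\qquad\eta\le\theta\le1 .
\end{equation*}

Write $\zeta=\zeta_k$ and $\bar\zeta=\E_z[\zeta|\xi]$. The variable $\bar\zeta$ is the average of $M_k(x)$ over the particles of $z$. Hence $\E_z\bar\zeta^\theta\ge a_k(\theta)$ by concavity, whatever the types of these particles are. Further,
\begin{equation*}
\E_z\zeta=\E_z\bar\zeta\quad\text{and}\quad\E_z\zeta^\theta\ge\E_z\bar\zeta^\theta-\big(\E_z|\zeta-\bar\zeta|\big)^\theta .
\end{equation*}
By Lemma~\ref{L1} we can therefore choose $N$ and $A>1$ so that
\begin{equation}\label{onestep}
\E_z\big[\zeta^\theta;\,A^{-1}\le\zeta\le A\big]\ge\beta^k+\varepsilon
\end{equation}
in each of the following two cases:
\begin{itemize}
\item $|z|\ge N$ and $\theta\in[\eta,1]$;
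\item $z\ne0$ and $\theta=1$.
\end{itemize}

Take $\gamma>0$ so small that $(\beta^k+\varepsilon)e^{-\gamma\log^2A}\ge\beta^k$. Define
\begin{equation*}
\vartheta(t):=\max\big\{\eta,\ 1-\gamma(t-\log N)^+\big\},\qquad
V(u):=\exp\int_0^{\log u}\vartheta(t)\,dt,\qquad V(0):=0 .
\end{equation*}
Since $\vartheta$ is $\gamma$-Lipschitz,
\begin{equation*}
V(uv)\ge V(u)\,v^{\vartheta(\log u)}e^{-\gamma\log^2A},\qquad u>0,\quad A^{-1}\le v\le A .
\end{equation*}
For every $z\ne0$, inequality \eqref{onestep} applies with $\theta=\vartheta(\log|z|)$, because this exponent equals $1$ when $|z|\le N$. Consequently,
\begin{equation*}
\E_zV(|Z_k|)\ge\beta^kV(|z|)\quad\text{for all }z .
\end{equation*}

We iterate this inequality. Since $V(1)=1$ and $V(u)\le Cu^\eta$ for $u\ge1$, we obtain $\E_x|Z_{jk}|^\eta\ge c\beta^{jk}$ for all $x$ and $j$. If $(j-1)k\le n\le jk$ then $\E_x|Z_{jk}|^\eta\le m^k\E_x|Z_n|^\eta$ by Jensen's inequality. Hence
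\begin{equation}\label{lower}
\inf_x\E_x|Z_n|^\eta\ge c\beta^n,\qquad n\ge1,
\end{equation}
and part (b) is proved.

If $0<\beta<\rho$, then \eqref{lower} holds for every $\eta\in(0,1)$, with $c$ depending on $\eta$. By H\"older's inequality,
\begin{equation*}
\E_x|Z_n|^\eta\le\PP_x(|Z_n|>0)^{1-\eta}\,m^{n\eta}.
\end{equation*}
Thus
\begin{equation*}
\liminf_{n\to\infty}\Big(\inf_x\PP_x(|Z_n|>0)\Big)^{1/n}\ge(\beta m^{-\eta})^{1/(1-\eta)} .
\end{equation*}
Letting $\eta\downarrow0$ and then $\beta\uparrow\rho$, we get the lower bound in both statements of part (a).

\section{Proof of Theorem~\ref{T2}}

\subsection{Moment sums and the upper bound}\label{S31}

Write $D=D(\mu,s)$. Let $W_n$ be the set of words $w$ such that $r_w\le2^{-n}$ and no proper prefix of $w$ has this property. The cylinders of these words partition the sequence space. By \textbf{H2} we have $r_{wv}\asymp r_wr_v$. Hence $r_w\asymp2^{-n}$ for $w\in W_n$, and a word of $W_{n+k}$ extends its prefix in $W_n$ by at most $C(k+1)$ letters. The extension may be empty, so we count a particle among its own descendants.

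Fix a point $x_w\in J_w$ for each $w$, and call it the \textit{position} of a particle with word $w$. For $Q\in\mathcal{D}_n$ let $3Q$ be the union of $Q$ and its $3^d-1$ neighbours. If $w\in W_n$ and $J_w$ meets $Q$, then $J_w\subset3Q$.

For a finite measure $\sigma$ and $\theta\in(0,1]$ put
\begin{equation*}
S_n(\sigma,\theta):=\sum_{Q\in\mathcal{D}_n}\sigma(Q)^\theta,\qquad S_n(\theta):=S_n(\mu,\theta).
\end{equation*}
The function $u^\theta$ is subadditive. Hence two partitions give comparable sums if each set of either partition meets a bounded number of sets of the other. Likewise, $S_n(\sigma,\theta)$ changes by at most a bounded factor if the mass of $\sigma$ is moved over distances not exceeding $2^{-n}$. Together with \textbf{H2}, these two facts give, for $w\in W_n$,
\begin{equation}\label{compare}
S_{n+k}\Big(\sum_{v:\,wv\in W_{n+k}}\nu[v]\delta_{x_{wv}},\theta\Big)\asymp S_{n+k}(f_w\mu,\theta)\asymp S_k(\theta).
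\end{equation}
The constants do not depend on $n$, $k$, $w$ or $\theta$.

We next recall the argument of Peres and Solomyak~\cite{PS00} showing that $\tau(\theta)$ is a limit. For $Q\in\mathcal{D}_n$ let $\sigma_Q$ be the sum of $\nu[w]f_w\mu$ over all $w\in W_n$ with $x_w\in Q$. This measure is carried by $3Q$, and $\mu\ge c\sum_Q\sigma_Q$ by \textbf{H3}. Using the concavity of $S_{n+k}(\cdot,\theta)$ and \eqref{compare}, we obtain
\begin{equation*}
S_{n+k}(\theta)\ge c\sum_QS_{n+k}(\sigma_Q,\theta)\ge c\sum_Q\sigma_Q(\mathbb{R}^d)^\theta S_k(\theta)\ge cS_n(\theta)S_k(\theta).
\end{equation*}
Therefore $k^{-1}\log_2S_k(\theta)\to-\tau(\theta)$ for $0<\theta\le1$. Put
\begin{equation*}
D_k:=\inf_{0<\theta\le1}\big(s\theta+k^{-1}\log_2S_k(\theta)\big).
\end{equation*}
Since $S_k$ is non-increasing in $\theta$, rounding $\theta$ up to a multiple of $1/N$ increases the expression in brackets by at most $s/N$. Letting $k\to\infty$ and then $N\to\infty$, we get
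\begin{equation}\label{Dk}
\liminf_{k\to\infty}D_k\ge D .
\end{equation}

If $K$ meets $Q\in\mathcal{D}_n$, then there is a particle with a word $w\in W_n$ such that $J_w$ meets $Q$. By \textbf{H4},
\begin{equation}\label{hit}
\PP(K\cap Q\ne\emptyset)\le\min\{1,\ C2^{sn}\mu(3Q)\}.
\end{equation}
Since $\min(1,u)\le u^\theta$, it follows that
\begin{equation}\label{cover}
\E\,\#\{Q\in\mathcal{D}_n:K\cap Q\ne\emptyset\}\le C\inf_{0<\theta\le1}2^{sn\theta}S_n(\theta)\le2^{nD+o(n)} .
\end{equation}
By the Borel--Cantelli lemma, the upper box dimension of $K$ is almost surely at most $D$. In proving the lower bound we may assume that $D>0$.

\subsection{The associated BPRE}

Take a particle with a word $w\in W_n$. Call a cube of $\mathcal{D}_{n+l}$ \textit{occupied} if it contains the position of a descendant of this particle with a word in $W_{n+l}$. Let $U(l)$ be the infimum, over all $n$ and $w\in W_n$, of the expected number of occupied cubes.

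\begin{lemma}\label{L2}
We have $U(l)>0$ for all $l$, and $\liminf_{l\to\infty}l^{-1}\log_2U(l)\ge D$.
\end{lemma}

\begin{proof}
Fix $k$. If $w\in W_n$ and $wv\in W_{n+k}$, then the expected number of descendants with word $wv$ of one particle with word $w$ is
\begin{equation}\label{means}
m_{wv}/m_w\asymp2^{ks}\nu[v].
\end{equation}
All these descendants are born within $C(k+1)$ generations. By Lemma~\ref{L1}, applied with words as types and a trivial environment, their total numbers are uniformly integrable over $n$ and $w$. By \eqref{means} the expectations of these numbers are bounded away from zero. So is therefore the probability that there is at least one such descendant. In particular, $U(k)>0$.

We now define a BPRE whose types are the pairs $(n,w)$ with $w\in W_n$. For $Q\in\mathcal{D}_n$, the cube $3Q$ consists of $R:=(3\cdot2^k)^d$ cubes of $\mathcal{D}_{n+k}$, which we number in lexicographic order. Let the variables $\xi_j$ be uniform on $\{1,\ldots,R\}$ and independent of the original branching process. Consider a particle of type $(n,w)$ in generation $j-1$ of the BPRE, and let $Q\in\mathcal{D}_n$ contain $x_w$. Its children in the BPRE are those of its descendants with words $wv\in W_{n+k}$ whose positions lie in the subcube of $3Q$ with number $\xi_j$. Such a child has type $(n+k,wv)$.

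We have already checked \textbf{H1} for this process. By \eqref{means} and \eqref{compare},
\begin{equation*}
a_1(\theta)\ge cR^{-1}2^{ks\theta}S_k(\theta)\ge cR^{-1}2^{kD_k},\qquad0<\theta\le1,
\end{equation*}
where $c$ does not depend on $k$. This gives \textbf{H0}. Theorem~\ref{T1} and \eqref{sup} now imply that, for all large $j$,
\begin{equation}\label{applied}
R^j\inf_{(n,w)}\PP_{(n,w)}(|Z_j|>0)\ge\big(\tfrac c2\,2^{kD_k}\big)^j .
\end{equation}

Start the process from one particle of type $(n,w)$. The $R^j$ values of $(\xi_1,\ldots,\xi_j)$ correspond to the chains of cubes $Q_0,\ldots,Q_j$ such that
\begin{equation*}
x_w\in Q_0,\qquad Q_i\in\mathcal{D}_{n+ik},\qquad Q_i\subset3Q_{i-1}.
\end{equation*}
If the process survives along such a chain, then $Q_j$ is occupied. At most $3^{dj}$ chains end in a given cube. Hence \eqref{applied} yields
\begin{equation*}
U(jk)\ge(c'2^{kD_k})^j
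\end{equation*}
for large $j$, with $c'$ independent of $k$. By the first paragraph of the proof, $U(i+jk)\ge c_kU(jk)$ for $0\le i<k$ and some $c_k>0$. The lower limit in the lemma is therefore at least $D_k+k^{-1}\log_2c'$. It remains to use \eqref{Dk}.
\end{proof}

\subsection{A measure of full dimension}\label{S33}

As in \cite{DG,Fa89}, we extract a well separated subtree. Take positive integers $l_1,l_2,\ldots$ and put
\begin{equation*}
n_j:=l_1+\cdots+l_j,\qquad P_j:=\prod_{i=1}^j4^{-d}U(l_i).
\end{equation*}
Level $0$ of the subtree consists of one particle with a word in $W_n$. Level $j$ will consist of particles with words in $W_{n+n_j}$, selected as follows.

For each particle of level $j-1$, consider the cubes of $\mathcal{D}_{n+n_j}$ occupied by its descendants. Divide them into $4^d$ classes according to their coordinates modulo $4$. Take a largest class, and choose one descendant in each of its cubes by a fixed rule which does not look at later generations. The expected size of this family is at least $4^{-d}U(l_j)$. We keep or discard the whole family according to an independent coin, biased so that the expected size becomes exactly $4^{-d}U(l_j)$. The retained families form level $j$.

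A family on level $j$ has at most $3^d2^{dl_j}$ members, and the sets $J_w$ of two distinct members are at distance at least $2^{-n-n_j}$ from each other. Given the first $j$ levels, the particles of level $j$ have independent futures.

Let $\sigma_j$ put mass $1/P_j$ at the position of each particle of level $j$. The mass which $\sigma_j$ gives to the descendants of a fixed selected particle is a non-negative martingale in $j$. Hence $\sigma_j$ converges weakly, almost surely, to a measure $\sigma$ carried by $K$.

\begin{lemma}\label{L3}
Let $t>0$ and assume that
\begin{equation}\label{series}
\sum_{j\ge1}2^{tn_j+dl_j}/P_j<\infty .
\end{equation}
Then, almost surely, $\sigma$ vanishes on all sets of Hausdorff dimension less than $t$. Moreover, $\PP(\sigma\ne0)\ge c$, where $c>0$ does not depend on the initial particle.
\end{lemma}

\begin{proof}
Consider the ordered pairs of particles of level $j$ whose ancestors first differ on level $i$. The positions in such a pair are at least $2^{-n-n_i}$ apart. The expected number of such pairs is at most
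\begin{equation*}
P_i\cdot3^d2^{dl_i}\cdot(P_j/P_i)^2 .
\end{equation*}
The expected number of diagonal pairs is $P_j$. Therefore
\begin{equation*}
\E\iint\max\{|x-y|,2^{-n-n_j}\}^{-t}\,\sigma_j(dx)\sigma_j(dy)\le C2^{tn}\sum_{i=1}^j2^{tn_i+dl_i}/P_i .
\end{equation*}
By weak convergence and Fatou's lemma, $\iint|x-y|^{-t}\sigma(dx)\sigma(dy)$ is almost surely finite. The first claim follows from the energy criterion for Hausdorff dimension.

The same estimate with $t=0$ shows that the mean one martingale $\sigma_j(\mathbb{R}^d)$ is bounded in $L^2$, uniformly in the initial particle. The second claim follows from the Cauchy--Schwarz inequality.
\end{proof}

Choose $l_j=j$. Then $l_j=o(n_j)$, and $\log_2P_j\ge(D-o(1))n_j$ by Lemma~\ref{L2}. Thus \eqref{series} holds for all $t<D$ at once. We conclude that, with probability at least $c$,
\begin{equation}\label{full}
\begin{gathered}
K\text{ carries a non-zero measure which vanishes}\\
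\text{on every set of Hausdorff dimension less than }D .
\end{gathered}
\end{equation}

The same bound holds for the descendants of any particle with a word in $W_n$. Let $\mathcal{F}_n$ be generated by the branching process stopped at the words of $W_n$. On $\{K\ne\emptyset\}$ we then have $\PP(\dim_HK\ge D\,|\,\mathcal{F}_n)\ge c$ for all $n$. By L\'evy's zero-one law, $\dim_HK\ge D$ almost surely on this event. Part (a) is proved.

\subsection{All projections simultaneously}

Let $K$ be a fractal percolation, and put $D(\pi):=D(\pi\mu,s)$. The set $\pi K$ is the random Cantor set of the maps $x\mapsto(x+\pi i)/L$, where $i\in\{0,\ldots,L-1\}^d$ and $m_i>0$. If their attractor is a point then $D(\pi)=0$. Otherwise the preceding subsections apply after rescaling.

For the lower bound we use the stability of separated subsets under small changes of the projection, an idea familiar from \cite{PSh,HS}. Fix a rational $t>0$ and a map $\pi_0$ with $D(\pi_0)>t$. Carry out the construction of Section~\ref{S33} for $\pi_0K$ with all $l_j$ equal to one number $l$, chosen so that $4^{-d}U(l)>2^{tl}$. Then \eqref{series} holds. The infinite lines of the selected subtree define a compact set $K'\subset K$, and
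\begin{equation*}
\dim_HK'\ge\dim_H\pi_0K'\ge t
\end{equation*}
with probability at least $c$. On $\{K\neq\emptyset\}$ the number of particles tends to infinity, and the particles of one generation give independent trials. Hence, almost surely on this event, some trial succeeds.

If the lines leading to $x,y\in K'$ first differ on level $j$, then
\begin{equation*}
|x-y|\le C2^{-n-(j-1)l}\quad\text{and}\quad|\pi_0x-\pi_0y|\ge c2^{-n-jl}.
\end{equation*}
Thus $|\pi_0x-\pi_0y|\ge\delta|x-y|$ on $K'$, where $\delta=\delta(\pi_0,t)>0$ is not random. Every $\pi$ with $\|\pi-\pi_0\|<\delta$ is then bi-Lipschitz on $K'$, and so $\dim_H\pi K\ge t$. Countably many such balls cover the set $\{\pi:D(\pi)>t\}$. Taking all rational $t$, we obtain $\dim_H\pi K\ge D(\pi)$ for all $\pi$, almost surely on $\{K\ne\emptyset\}$.

For the upper bound, let $N_n(\pi)$ be the least number of balls of radius $L^{-n}$ covering $\pi K$. For rational $t>0$ and $A\in\mathbb{N}$ put
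\begin{equation*}
\Pi=\Pi(t,A):=\{\pi:\ \|\pi\|\le A,\ \E N_n(\pi)\le AL^{nt}\text{ for all }n\ge0\}.
\end{equation*}
By \eqref{cover}, every $\pi$ with $D(\pi)<t$ lies in $\Pi(t,A)$ for some $A$.

Fix an integer $k\ge2$ and let $y_n:=\sup_{\pi\in\Pi}\E N_n(\pi)^k<\infty$. The variable $N_n(\pi)$ is dominated by a sum of $L^{dl}$ independent copies of $N_{n-l}(\pi)$. Rosenthal's inequality states that
\begin{equation*}
\E\Big(\sum_iX_i\Big)^k\le C_k\Big[\Big(\sum_i\E X_i\Big)^k+\sum_i\E X_i^k\Big]
\end{equation*}
for independent $X_i\ge0$. Choosing $l$ with $L^{dl}\ge C_k$, we get $y_n\le CL^{knt}+L^{2dl}y_{n-l}$, and hence $y_n\le CL^{knt+2dn}$. Therefore
\begin{equation*}
\sup_{\pi\in\Pi}\PP\big(N_n(\pi)>L^{n(t+\varepsilon)}\big)\le CL^{(2d-k\varepsilon)n}.
\end{equation*}
The set $\Pi$ contains an $L^{-n}$-net with $O(L^{d^2n})$ points, and moving $\pi$ by $L^{-n}$ changes $N_n(\pi)$ by at most a bounded factor. Take $k>(d^2+2d)/\varepsilon$. By the Borel--Cantelli lemma, almost surely the upper box dimension of $\pi K$ is at most $t+\varepsilon$ for all $\pi\in\Pi$. Letting $t$, $A$ and $\varepsilon$ run through countable sets, we complete the proof of part (b).

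\section{Proof of Theorem~\ref{T3}}

\subsection{Moments of order at most one}

The use of a percolation set to test the dimension of a deterministic set goes back to Hawkes~\cite{Ha} and Lyons~\cite{Ly}. Here we adapt the percolation to the measure $\mu$.

Put $g(\theta):=\alpha\theta-\tau(\theta)$ and $g(0):=g(0+)$. The function $g$ is convex and continuous on $[0,1]$, and the assumption on $\alpha$ means that
\begin{equation}\label{slopes}
g'(0+)\le0\le g'(1-).
\end{equation}
In particular, $\tau^*(\alpha)=\min_{[0,1]}g=D(\mu,\alpha)=:D$. On $(0,1]$ the function $\tau$ is non-decreasing and non-positive, and $\tau'(0+)>0$. Hence $g>0$ on $[0,1]$, and $D>0$.

Let $Q_n(x)$ be the cube of $\mathcal{D}_n$ containing $x$. Then $x\in E(\alpha)$ if and only if $\mu(3Q_n(x))=2^{-\alpha n+o(n)}$. For every real $a$ and $\theta\in(0,1]$,
\begin{equation}\label{heavy}
\#\{Q\in\mathcal{D}_n:\ \mu(3Q)\ge2^{-(\alpha+a)n}\}\le2^{(g(\theta)+a\theta)n+o(n)} .
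\end{equation}
Letting $a\downarrow0$ gives the standard bound $\dim_HE(\alpha)\le D$.

For the lower bound put $m_w:=\nu[w]r_w^{-\alpha}$. Let a particle with word $w$ have independent Poisson numbers of children with words $wi$, with means $m_{wi}/m_w$. These means are bounded, so \textbf{H4} holds with $s=\alpha$. Let $K$ be the resulting random Cantor set.

Fix $\varepsilon>0$. Call a cube $Q\in\mathcal{D}_n$ \textit{heavy} if $\mu(3Q)\ge2^{-(\alpha-\varepsilon)n}$, and \textit{light} if $\mu(3Q)\le2^{-(\alpha+\varepsilon)n}$. By \eqref{heavy}, there are at most $2^{(g(\theta)-\varepsilon\theta)n+o(n)}$ heavy cubes. By \eqref{hit}, the expected number of light cubes meeting $K$ is at most
\begin{equation*}
C2^{\alpha n}\,2^{-(\alpha+\varepsilon)(1-\theta)n}\sum_{Q\in\mathcal{D}_n}\mu(3Q)^\theta\le2^{(g(\theta)-\varepsilon(1-\theta))n+o(n)} .
\end{equation*}

We claim that
\begin{equation*}
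\inf_{0<\theta\le1}\big(g(\theta)-\varepsilon\theta\big)<D\quad\text{and}\quad\inf_{0<\theta\le1}\big(g(\theta)-\varepsilon(1-\theta)\big)<D .
\end{equation*}
The first inequality is clear if $g$ attains its minimum at some $\theta>0$. Otherwise $g(0)=D$ and, by \eqref{slopes}, $g'(0+)=0$, so that a small $\theta$ will do. The second inequality is proved in the same way at the endpoint $1$.

Thus there is $t\in(0,D)$ such that
\begin{equation*}
\E\sum_n2^{-tn}\,\#\{Q\in\mathcal{D}_n:\ Q\text{ is heavy or light, and }Q\cap K\ne\emptyset\}<\infty .
\end{equation*}
Let $K_\varepsilon$ be the set of $x\in K$ for which $Q_n(x)$ is heavy or light for infinitely many $n$. The last bound shows that $\dim_HK_\varepsilon\le t<D$ almost surely.

We may therefore fix a realization for which \eqref{full} holds and $\dim_HK_{1/j}<D$ for all $j\in\mathbb{N}$. The measure in \eqref{full} vanishes on every $K_{1/j}$. Hence it is carried by the set $K\setminus\bigcup_jK_{1/j}$, which is contained in $E(\alpha)$. It follows that $\dim_HE(\alpha)\ge D$, and part (a) is proved.

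\subsection{Moments of order greater than one}

Let $\nu$ be the law of $(\omega_k)$. For a word $w$ of length $|w|=n$ put $x_w:=\sum_{k\le n}w_k\beta^{k-1}$. The points coded by sequences starting with $w$ lie in the interval $I_w:=[x_w,x_w+3\beta^n]$.

Put $\varphi(\theta):=(1/3)^\theta+(2/3)^\theta$. The function $\log\varphi(\theta)-(\theta-1)\log\beta$ is strictly convex and vanishes at $1$. For $2^{2/3}/3<\beta<5/9$ it has a negative derivative at $1$ and is positive at $2$. Hence it has a second zero $\theta_0\in(1,2)$, at which its derivative is positive. This means that
\begin{equation*}
\varphi(\theta_0)=\beta^{\theta_0-1},\qquad\alpha_0:=\frac{\varphi'(\theta_0)}{\varphi(\theta_0)\log\beta}<1 .
\end{equation*}

We use the following transversality estimate, see \cite{So,PS96}. There is a constant $C$ such that, for every power series $h(\beta)=\pm1+\sum_{k\ge1}h_k\beta^k$ with $h_k\in\{-1,0,1\}$ and for every $u>0$,
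\begin{equation}\label{transv}
\operatorname{Leb}\{\beta\in[1/2,2^{-2/3}]:\ |h(\beta)|\le u\}\le Cu .
\end{equation}
The next computation is that of Peres and Solomyak~\cite{PS98}, except that we remove the words having a prefix of large weight.

For $A\in\mathbb{N}$ and rational $\kappa\in(0,1]$, let $G=G(A,\kappa)$ be the set of words all of whose prefixes $u$ satisfy $\nu[u]\le A\kappa^{|u|}$. For rational $\theta\in(1,2]$ put
\begin{equation*}
\Sigma_n(\beta):=\sum_{w\in G,\,|w|=n}\nu[w]\,\mu\big(B(x_w,5\beta^n)\big)^{\theta-1}.
\end{equation*}
Split the mass of the ball according to the length $k\le n$ of the common prefix of $\omega$ and $w$. Let $1/2<\beta_1\le2^{-2/3}$. By \eqref{transv} and Fubini's theorem, the integral of the $k$th part over $\beta\in[1/2,\beta_1]$ is at most $C\nu[w_1\ldots w_k]\beta_1^{n-k}$. For $k=n$ this bound is trivial. Since $u\mapsto u^{\theta-1}$ is subadditive and concave,
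\begin{equation*}
\int_{1/2}^{\beta_1}\Sigma_n(\beta)\,d\beta\le C\sum_{k=0}^n\beta_1^{(n-k)(\theta-1)}\sum_{u\in G,\,|u|=k}\nu[u]^\theta .
\end{equation*}
If the inner sum is $O(\beta_1^{k(\theta-1)})$, then by the Borel--Cantelli lemma $\Sigma_n(\beta)\le n^3\beta_1^{n(\theta-1)}$ for almost all $\beta\in[1/2,\beta_1]$ and all large $n$. We apply this to all rational $\beta_1$. As a result, for almost every $\beta$ and all $A,\kappa,\theta$ as above,
\begin{equation}\label{implication}
\sum_{u\in G,\,|u|=k}\nu[u]^\theta=O\big(\beta^{k(\theta-1)}\big)\quad\Longrightarrow\quad\Sigma_n(\beta)\le\beta^{n(\theta-1)+o(n)} .
\end{equation}
Fix such a $\beta$.

We first compute $\tau^*$. For $\kappa=1$ the set $G$ contains all words, and
\begin{equation*}
\Sigma_n(\beta)\ge\int\mu\big(B(x,\beta^n)\big)^{\theta-1}\mu(dx).
\end{equation*}
Hence \eqref{implication} gives $\tau(\theta)\ge\theta-1$ for $1<\theta<\theta_0$. The opposite bound holds by H\"older's inequality. Thus $\tau(\theta)=\theta-1$ on $[1,\theta_0]$ and, by concavity, $\tau(\theta)\le\theta-1$ for all $\theta>0$.

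For $\theta\ge1$ the function $u^\theta$ is superadditive, so the moment sum of $\mu$ at scale $\beta^n$ is at least $c\sum_{|w|=n}\nu[w]^\theta=c\varphi(\theta)^n$. Consequently,
\begin{equation*}
\tau(\theta)\le\frac{\log\varphi(\theta)}{\log\beta}\le\theta_0-1+\alpha_0(\theta-\theta_0),\qquad\theta\ge\theta_0 .
\end{equation*}
It follows that $\tau'(\theta_0+)\le\alpha_0<1=\tau'(\theta_0-)$ and
\begin{equation}\label{legendre}
\tau^*(\alpha)=1-\theta_0(1-\alpha),\qquad\alpha_0\le\alpha\le1 .
\end{equation}
This quantity is positive, since at $\alpha_0$ it equals the entropy of the distribution $(\nu[i]^{\theta_0}/\varphi(\theta_0))_{i=0,1}$ divided by $\log(1/\beta)$.

Now let $\alpha\in(\alpha_0,1)$, and choose a rational $\kappa$ with $\beta^\alpha<\kappa<\beta^{\alpha_0}$. By the definition of $\alpha_0$, there is $\theta_1<\theta_0$ such that $\kappa^{\theta_0-\theta_1}\varphi(\theta_1)<\varphi(\theta_0)=\beta^{\theta_0-1}$. By continuity there is a rational $\theta\in(\theta_0,2)$ with
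\begin{equation*}
\kappa^{\theta-\theta_1}\varphi(\theta_1)<\beta^{\theta-1}\quad\text{and}\quad1-\theta(1-\alpha)>0 .
\end{equation*}
For every $A$,
\begin{equation*}
\sum_{u\in G(A,\kappa),\,|u|=k}\nu[u]^\theta\le(A\kappa^k)^{\theta-\theta_1}\varphi(\theta_1)^k=O\big(\beta^{k(\theta-1)}\big),
\end{equation*}
so that \eqref{implication} applies.

Fix $\varepsilon>0$. Since $\beta^\alpha<\kappa$, the set $E(\alpha)$ is covered by the sets
\begin{equation*}
E_A:=\big\{x:\ \mu(B(x,4\beta^k))\le A\kappa^k\text{ and }\mu(B(x,\beta^k))\ge A^{-1}\beta^{k(\alpha+\varepsilon)}\text{ for all }k\ge0\big\},
\end{equation*}
$A\in\mathbb{N}$. Let $x\in E_A$, and consider the words $w$ of length $n$ for which $I_w$ meets $B(x,\beta^n)$. Every prefix $u$ of such a word satisfies $I_u\subset B(x,4\beta^{|u|})$, and so $w\in G(A,\kappa)$. These words have total weight at least $\mu(B(x,\beta^n))$, and $B(x_w,5\beta^n)\supset B(x,\beta^n)$ for each of them. Their contribution to $\Sigma_n(\beta)$ is therefore at least
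\begin{equation*}
\mu\big(B(x,\beta^n)\big)^\theta\ge A^{-\theta}\beta^{n\theta(\alpha+\varepsilon)} .
\end{equation*}
Points at distance at least $9\beta^n$ from each other give disjoint sets of words. Hence a $9\beta^n$-separated subset of $E_A$ has at most $\beta^{n(\theta-1)-n\theta(\alpha+\varepsilon)+o(n)}$ points, and the upper box dimension of $E_A$ is at most $1-\theta(1-\alpha)+\theta\varepsilon$. Taking the union over $A$ and letting $\varepsilon\downarrow0$, we get from \eqref{legendre} that
\begin{equation*}
\dim_HE(\alpha)\le1-\theta(1-\alpha)<1-\theta_0(1-\alpha)=\tau^*(\alpha).
\end{equation*}
This proves part (b).

\end{document}
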